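\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hyp}{Hypothesis}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\Rm}{\mathbb{R}}
\newcommand{\Zm}{\mathbb{Z}}
\newcommand{\Tm}{\mathbb{T}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\mJ}{\mathcal{J}}

\begin{document}

\title[Generic horseshoes for non-convex Hamiltonians]{Generic horseshoes in the sense of Ma\~n\'e for non-convex Hamiltonians on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a real analytic coercive Hamiltonian on $\Tm^n\times\Rm^n$, $n\geq2$, with no convexity assumption. On an energy level which is transverse to the fibers and surrounds a Lagrangian section, a $C^\infty$ generic potential produces transverse homoclinic orbits, and hence positive topological entropy.
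\end{abstract}
\maketitle

\section{Introduction}

Following Ma\~n\'e \cite{M}, one can ask which properties a fixed Hamiltonian $H$ acquires when a generic potential is added to it. Aslani and Bernard \cite{AB} showed that convexity is not needed to control, in this way, the linearized dynamics along periodic orbits. Behind such local results lies a global question which goes back to Poincar\'e: does a generic system have a transverse homoclinic orbit, and therefore a horseshoe? We give a positive answer for a large class of energy levels in $\Tm^n\times\Rm^n$. It holds in every dimension and in the $C^\infty$ topology. The system is not assumed to be close to an integrable one, and the level is not assumed to be convex or of contact type.

Takens \cite{T} proved the generic existence of homoclinic points for conservative systems in the $C^1$ topology. In the $C^\infty$ topology, the question is well understood for geodesic and Reeb flows with two degrees of freedom \cite{KW,CMa,CDHR}. In higher dimension, Contreras \cite{Co} proved that horseshoes are dense among geodesic flows for the $C^2$ topology on metrics. His proof has two cases. A non-hyperbolic closed geodesic yields a horseshoe after a smooth perturbation, whereas the case where all closed geodesics are hyperbolic requires a Franks lemma, which is only available in the $C^2$ topology. This program was carried out for potentials and convex Hamiltonians in \cite{O,RR,B24,CM,CMP}, with the same restriction. There are also variational constructions of chaotic geodesics on tori, see \cite{BR}, which rely on minimization and hence on convexity. We go in the direction opposite to \cite{Co}: we first make an orbit hyperbolic, and then show that hyperbolicity forces connecting orbits.

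The following notions are taken from \cite{AB}, where the first one is called fiberwise isoenergetic non-degeneracy.

\begin{definition}
A point $x\in T^*M$ is a \emph{twist point} of $H$ if
$$
\Delta(x):=\det\begin{bmatrix}\partial^2_{pp}H(x)&\partial_pH(x)\\ \partial_pH(x)^T&0\end{bmatrix}\neq0.
$$
A time is \emph{neat} for a periodic orbit if the projected orbit has non-zero velocity at that time, and visits the corresponding point only once per minimal period.
\end{definition}

At a twist point, the trace of the energy level on the fiber has a non-degenerate second fundamental form. Adding a potential does not change the set of twist points. We begin with a local statement, valid on any manifold.

\begin{theorem}\label{thm-hyp}
Let $H:T^*M\to\Rm$ be smooth, and let $\theta$ be a zero energy periodic orbit which passes through a twist point at a neat time. Then there are potentials $u$, arbitrarily small in the $C^\infty$ topology, such that $H+u$ has a hyperbolic zero energy periodic orbit which has a neat time and is homotopic to an iterate of $\theta$.
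\end{theorem}

The proof is in Section \ref{sec-hyp}. It combines the perturbation lemma of \cite{AB} with the local description of Section \ref{sec-loc}, and the new orbit is a subharmonic in the spirit of Birkhoff and Lewis.

From now on $M=\Tm^n$ with $n\geq2$. We call $H$ \emph{coercive} if it tends to $+\infty$ as $|p|\to\infty$. Given a finite union $\Theta$ of hyperbolic periodic orbits, a \emph{cycle} of $\Theta$ is a sequence of orbits $z_1,\dots,z_r$, not contained in $\Theta$, such that $z_i\subset W^u(\theta_i)\cap W^s(\theta_{i+1})$ for some orbits $\theta_i$ of $\Theta$, the indices being taken modulo $r$. A cycle with $r=1$ is a homoclinic orbit.

\begin{theorem}\label{thm-cycle}
Let $H$ be a smooth coercive Hamiltonian on $\Tm^n\times\Rm^n$, and let $U\geq0$ be a smooth bounded function on $\Tm^n\times\Rm^n$. Let $\Theta$ be the union of the zero energy orbits of $H$ which are contained in $V:=\{U=0\}$. Assume that $V$ is a neighborhood of $\Theta$, and that $\Theta$ consists of finitely many hyperbolic periodic orbits, at least one of which is non-contractible. Then $\Theta$ has a cycle for $H-\lambda U$, for some $\lambda\in[0,1]$.
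\end{theorem}

No assumption is made on the indices of the orbits, and $U$ can be as small as we wish. Coercivity cannot be omitted. For $H=p_1+p_2\sin q_2$ on $\Tm^2\times\Rm^2$, with angles taken modulo $2\pi$, and for any potential, the zero level has exactly two periodic orbits, both hyperbolic. There is no cycle, because $\dot q_2=\sin q_2$.

Theorem \ref{thm-cycle} is proved in Section \ref{sec-cycle}, using Chaperon's discrete action \cite{Ch}. Compactness comes from Struwe's monotonicity trick \cite{St}; for earlier work on homoclinic orbits in families of energy levels, see Bernard \cite{B02}. The idea of confronting high iterates of a hyperbolic orbit with a bound independent of the iterate is due to Ginzburg and G\"urel \cite{GG}. Here the bound comes from a comparison between two homology classes of loops, reminiscent of Seidel's morphism \cite{Se}.

To combine the two theorems, we consider the potentials $u$ for which the zero level of $H+u$ satisfies the following.

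\begin{hyp}\label{hyp}
The derivative $\partial_pH$ does not vanish on $\{H+u=0\}$, and $H+u$ is negative on the graph of some closed one-form.
\end{hyp}

If $H$ is coercive, these potentials form an open set $\mU_H\subset C^\infty(\Tm^n)$. For a convex $H$, the hypothesis says that the energy is above the strict critical value of Ma\~n\'e. It holds at all large energies if $H$ is a polynomial in $p$ whose top degree part is positive for $p\neq0$. It allows levels which are not of contact type, such as $\Tm^n\times\partial\Omega$ when $\partial\Omega$ is connected and $\Omega$ is not star-shaped. Here is the main result.

\begin{theorem}\label{thm-main}
Let $H$ be a real analytic coercive Hamiltonian on $\Tm^n\times\Rm^n$, $n\geq2$, and let $\alpha\in\Zm^n$ be primitive. There is an open and dense subset of $\mU_H$ all of whose elements $u$ have the following property:

The zero energy level of $H+u$ contains a hyperbolic periodic orbit which has a transverse homoclinic orbit, and whose homology class is a non-zero multiple of $\alpha$.
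\end{theorem}

By the Birkhoff--Smale theorem \cite{KH}, the level then contains a horseshoe. The flow on it has positive topological entropy, and the number of its periodic orbits grows at least exponentially with the period. By the Baire property, a generic $u$ satisfies the conclusion for all $\alpha$ at once, on a residual set of those energies $e$ for which $u-e\in\mU_H$.

Theorem \ref{thm-main} is proved in Sections \ref{sec-curve} and \ref{sec-trans}. The difficulty specific to potentials is that they cannot separate orbits with the same projection, and a non-convex $H$ may have many of these. This is where analyticity is used. We do not know whether it can be dropped, and our proof of Theorem \ref{thm-cycle} is specific to the torus.

\textit{Notations.}
The base has dimension $n=d+1$, and $\pi$ is the projection onto it. Potentials are smooth functions on the base. Hyperbolicity and transversality are meant inside the energy level. The linearized return map of a periodic orbit, restricted to its level, is denoted by $L(\theta,H)\in Sp(2d)$. A \emph{Jacobi field} is a solution of the linearized equation which is tangent to the level, taken modulo the Hamiltonian vector field. Its \emph{normal component} is its projection to the base, taken modulo the projected velocity. Homology of sublevel sets has coefficients in $\Zm/2$.

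\section{Orbit segments near a twist point}\label{sec-loc}

Let $x_0$ be a twist point of zero energy. We take coordinates $(t,y)\in\Rm\times\Rm^d$ on the base, with dual coordinates $(p_t,\eta)$, such that $\partial_{p_t}H(x_0)\neq0$. Near $x_0$, and for a small real number $v$, the equation $H+v=0$ can be solved as $p_t=-h(t,y,\eta,v)$, and $\partial_vh\neq0$. The twist condition means that $\partial^2_{\eta\eta}h$ is invertible. Once parametrized by $t$, the zero energy orbits of $H+w$ near $x_0$ are the solutions of the non-autonomous Hamiltonian $h(t,y,\eta,w(t,y))$.

Let $\ell(t,y,\dot y,v)$ be the local Legendre transform of $h$ in $\eta$, so that $\partial_v\ell=-\partial_vh\neq0$. We define a second order differential operator on curves by
$$
\Phi[y]:=\frac{\frac{d}{dt}\partial_{\dot y}\ell-\partial_y\ell}{\partial_v\ell},
$$
where all terms are evaluated at $(t,y(t),\dot y(t),0)$.

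\begin{lemma}\label{lem-loc}
Let $y(t)$, defined on a short interval, be $C^1$ close to the projected orbit of $x_0$.
\begin{itemize}
\item[(a)] The graph of $y$ has a unique lift to $\{H=0\}$ near $x_0$ along which $\partial_pH$ is tangent to the graph. If the potential $w$ vanishes on the graph, this lift is an orbit of $H+w$ if and only if $\partial_yw(t,y(t))=\Phi[y](t)$.
\item[(b)] If $\Phi[y]=0$, the linearization $J$ of $\Phi$ at $y$ is a second order operator with invertible leading coefficient. Taking normal components is an isomorphism from the Jacobi fields onto the kernel of $J$. In particular, the normal component of a non-zero Jacobi field has isolated zeros.
\item[(c)] If $\Phi[y]=0$, and if $w$ and $dw$ vanish on the graph, the only effect of $w$ on the linearized equations is to add $\partial_vh\,\partial^2_{yy}w$ to $\partial^2_{yy}h$.
\end{itemize}
\end{lemma}

\begin{proof}
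The lift is given by $\eta=\partial_{\dot y}\ell$ and $p_t=-h$. When $w$ vanishes on the graph, the Euler--Lagrange equation of $\ell(t,y,\dot y,w(t,y))$ reads $\frac{d}{dt}\partial_{\dot y}\ell-\partial_y\ell=\partial_v\ell\,\partial_yw$, which is (a). At a solution, $J$ is the Jacobi operator of $\ell$ divided by $\partial_v\ell$, and $\partial^2_{\dot y\dot y}\ell$ is invertible. This gives (b). Point (c) is the chain rule.
\end{proof}

\section{Creating a hyperbolic orbit}\label{sec-hyp}

This section contains the proof of Theorem \ref{thm-hyp}. We fix $r\geq3$. It suffices to find a potential which is arbitrarily small in the $C^r$ norm. Let $\chi$ be a cutoff function on $\Rm^d$, equal to $1$ near $0$ and with small support in the unit ball. Given a curve $B(t)$ of symmetric matrices, we set $w_B(t,y):=\chi(y)\,y^TB(t)y$. We use the following result, which follows from Theorem 5 and Proposition 6 of \cite{AB} as in the proof of Theorem 1 there.

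\begin{proposition}[Aslani, Bernard]\label{prop-AB}
Let $\theta$ be as in Theorem \ref{thm-hyp}. There are coordinates $(t,y)$ on a box around the neat point, which meets $\pi(\theta)$ exactly along the axis $y=0$, with the following property. For each short interval $I=\left]0,\delta\right[$, there are arbitrarily small potentials $w_0$, vanishing with their differential on $\pi(\theta)$, such that the differential at $B=0$ of the map
$$
B\longmapsto L(\theta,H+w_0+w_B)\in Sp(2d),
$$
defined on smooth curves $B$ with compact support in $I$, is onto.
\end{proposition}

We absorb $w_0$ in $H$. We choose a finite dimensional linear family $B_a$ on which the differential is onto, and set $H_a:=H+w_{B_a}$. Let $P_a$ be the return map of $H_a$ to the section $\{t=0\}$ of the zero level, in the coordinates $x=(y,\eta)$. We have $P_a(0)=0$, and $a\mapsto L_a:=dP_a(0)$ is a submersion near $0$.

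\textit{An almost closed orbit.}
Denote the eigenvalues of a symplectic matrix by $\mu_1^{\pm1},\dots,\mu_d^{\pm1}$. The condition
$$
\mu_1^{m_1}\cdots\mu_d^{m_d}\neq1\quad\text{for}\quad 0<\textstyle\sum|m_j|\leq r
$$
is open and dense. So there is an arbitrarily small $a_0$ such that $L:=L_{a_0}$ satisfies it, and such that the eigenvalues of $L$ on the unit circle are roots of unity. If there is no such eigenvalue, we are done. Otherwise, let $E$ be the corresponding real invariant subspace, of dimension $2c$, and let $N$ be the order of $L_{|E}$.

By the Birkhoff normal form theorem, there are symplectic coordinates, depending smoothly on $a$ near $a_0$, in which
$$
P_a=\bar P_a+O(|x|^r),\qquad dP_a=d\bar P_a+O(|x|^{r-1}).
$$
Here $\bar P_a$ is the composition of its linear part with the time one map of a polynomial in the $d$ products of conjugate eigencoordinates. In particular, $\bar P_a$ preserves $E\simeq\mathbb{C}^c$, and it rotates the coordinates $z_j$ of this space by angles $\vartheta_j(a,|z_1|^2,\dots,|z_c|^2)$. The map $a\mapsto\vartheta(a,0)\in\Rm^c$ is a submersion at $a_0$.

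Fix $z\in E$ with no zero coordinate, and let $x_\rho$ be the point with normal coordinates $\rho z$. For small $\rho>0$, the implicit function theorem provides $a(\rho)\to a_0$ such that the angles $\vartheta$ at $x_\rho$ are equal to $\vartheta(a_0,0)$. From now on $a=a(\rho)$. The point $x_\rho$ is $N$-periodic for $\bar P_a$, and we denote by $M_\rho$ the differential of $\bar P_a^N$ at this point. Then
\begin{equation}\label{eq-almost}
P_a^N(x_\rho)=x_\rho+O(\rho^r),\qquad dP^N_a(x_\rho)=M_\rho+O(\rho^{r-1}).
\end{equation}

\emph{The matrix $M_\rho$ is a limit of hyperbolic symplectic matrices.} Indeed, it preserves $E$ and the symplectic orthogonal of $E$. On the latter it is close to $L^N$, hence hyperbolic. On $E$, in action-angle variables, it has the form $\left[\begin{smallmatrix}\mathrm{Id}&S\\0&\mathrm{Id}\end{smallmatrix}\right]$ with $S$ symmetric. This block is the limit, as $\mu\to1$, of the hyperbolic symplectic matrices $\left[\begin{smallmatrix}\mu\,\mathrm{Id}&S\\0&\mu^{-1}\mathrm{Id}\end{smallmatrix}\right]$.

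\textit{Closing the orbit.}
For $0\leq j\leq N$, let $y_j(t)$, $t\in[0,\delta]$, be the projection of the orbit of $H_a$ issued from $P_a^j(x_\rho)$. By (\ref{eq-almost}), $y_N-y_0$ is $O(\rho^r)$ with all its derivatives. We also have $y_j=\rho Y_j+o(\rho)$, where $Y_j$ is the normal component of the Jacobi field of $H_{a_0}$ along $\theta$ issued from $L^jz$. For $0<j<N$ we have $L^jz\neq z$, so $Y_j-Y_0$ has finitely many zeros by Lemma \ref{lem-loc}.

Let $I'\subset I$ be a finite union of compact intervals which avoids all these zeros. The differential of $B\mapsto L(\theta,H_{a_0}+w_B)$ at $0$ is onto, and it is continuous for the $L^1$ norm. If $I\setminus I'$ has small measure, it is therefore still onto in restriction to a finite dimensional linear family $B'_b$ of curves supported in $I'$. There is $c_0>0$ such that, for small $\rho$,
$$
|y_j-y_0|\geq3c_0\rho\quad\text{on } I',\qquad 0<j<N.
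$$

Let $\varphi(t)$ be a smooth function which goes from $0$ to $1$ and is locally constant outside $I'$. We set
\begin{gather*}
\bar y:=(1-\varphi)y_N+\varphi y_0,\qquad \chi_\rho(t,y):=\chi\Big(\frac{y-\bar y(t)}{c_0\rho}\Big),\\
w(t,y):=\chi_\rho(t,y)\,\Phi[\bar y](t)\cdot(y-\bar y(t)),
\end{gather*}
where $\Phi$ is the operator associated with $H_a$. Since $\Phi[y_0]=\Phi[y_N]=0$, the function $\Phi[\bar y]$ is supported in $I'$, and it is $O(\rho^r)$ with all its derivatives. Hence $\|w\|_{C^r}=O(\rho)$.

By Lemma \ref{lem-loc}, $\bar y$ lifts to an orbit of $H_a+w$, which starts as $y_N$ and ends as $y_0$. The support of $w$ misses the rest of the projected orbit of $x_\rho$ during its first $N$ turns. So $H_a+w$ has a zero energy periodic orbit $\theta_\rho$ making $N$ turns around $\theta$, and the times at which it is above $I'$ on the strand $\bar y$ are neat. Along $\bar y$, we have $w=0$, $\partial_yw=O(\rho^r)$ and $\partial^2_{yy}w=0$. The coefficients of the linearized equations along $\theta_\rho$ thus differ by $O(\rho^r)$ from those along the orbit of $x_\rho$. With (\ref{eq-almost}), this gives
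$$
L(\theta_\rho,H_a+w)=M_\rho+O(\rho^{r-1}).
$$

\textit{Making it hyperbolic.}
The potentials
$$
w'_b(t,y):=\chi_\rho(t,y)\,(y-\bar y(t))^TB'_b(t)(y-\bar y(t))
$$
preserve the orbit $\theta_\rho$, and $\|w'_b\|_{C^r}=O(|b|\rho^{2-r})$. By Lemma \ref{lem-loc} (c), the maps $b\mapsto L(\theta_\rho,H_a+w+w'_b)$ converge in the $C^1$ topology, as $\rho\to0$, to
$$
b\longmapsto L^{N-1}L(\theta,H_{a_0}+w_{B'_b}),
$$
which is a submersion at $0$. So there is $c_1>0$ such that, for all small $\rho$ and $\epsilon$, the image of the ball $\{|b|\leq\epsilon\}$ contains the ball of radius $c_1\epsilon$ around $L(\theta_\rho,H_a+w)$. We can therefore reach a whole neighborhood of $M_\rho$, and in particular a hyperbolic matrix, with $b=O(\rho^{r-1})$. Then $\|w'_b\|_{C^r}=O(\rho)$, and we conclude by taking $\rho$ small.
\qed

\section{Cycles in monotone families}\label{sec-cycle}

We turn to Theorem \ref{thm-cycle}, and set $H_\lambda:=H-\lambda U$. Since $U\geq0$, we have $dU=0$ on $V$, so all the $H_\lambda$ have the same vector field on $V$. Each orbit $\theta$ of $\Theta$ has a continuation $\theta_h$ at small energies $h$, of minimal period $T_\theta(h)$. We choose disjoint compact neighborhoods $N_\theta\subset V$ of these orbits with two properties. A zero energy half orbit contained in $N_\theta$ is asymptotic to $\theta$. For small $h$, the only orbit of energy $h$ contained in $N_\theta$ is $\theta_h$.

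We assume throughout this section that $\Theta$ has no cycle for any $\lambda\in[0,1]$, and look for a contradiction.

\begin{lemma}\label{lem-limit}
Let $z_k$ be closed orbits of $H_{\lambda_k}$, with energies $h_k\to0$ and (not necessarily minimal) periods $T_k\to\infty$. If the integrals $\int_0^{T_k}U(z_k)\,dt$ are bounded, then for large $k$ the orbit $z_k$ is an iterate of $\theta_{h_k}$ for some $\theta$ in $\Theta$.
\end{lemma}

\begin{proof}
Otherwise we may assume that no $z_k$ is contained in one of the sets $N_\theta$, and that $\lambda_k\to\lambda$. The $z_k$ stay in a compact set. Any limit $z$ of time translates of the $z_k$ is a zero energy orbit of $H_\lambda$ along which $U$ is integrable and uniformly continuous. Its limit sets are thus invariant subsets of $V$. Being connected, each of them is an orbit of $\Theta$.

In particular, along a subsequence, there are times $s_k$ such that $z_k(s_k)$ converges to a point of some orbit $\theta$ of $\Theta$. Let $t_k$ be the first time after $s_k$ at which $z_k$ reaches $\partial N_\theta$. Then $t_k-s_k\to\infty$. A limit of $z_k(t_k+\cdot)$ has its past in $N_\theta$ and starts on $\partial N_\theta$. So it belongs to $W^u(\theta)\setminus\Theta$, and it converges in the future to an orbit $\theta'$ of $\Theta$. This orbit is in turn approached by a subsequence of the $z_k$, and we can repeat the argument with $\theta'$. As $\Theta$ has finitely many orbits, we end up with a cycle.
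\end{proof}

\textit{The modified Hamiltonians.}
Let $\gamma$ be a non-contractible orbit of $\Theta$, with homology class $\alpha\neq0$ and minimal period $T$. Since $n\geq2$, we can fix $\beta\in\Zm^n\setminus\Rm\alpha$. When the class of an orbit $\theta$ of $\Theta$ is a positive multiple of $\alpha$, we write it $m_\theta\alpha$. We choose $\kappa$ such that, for all these orbits,
\begin{equation}\label{eq-kappa}
2T(\kappa-1)>|T'_\theta(0)|/m_\theta.
\end{equation}
Let $f$ and $g$ be smooth functions on $\Rm$, locally constant on $\{|h|\geq1\}$, such that
$$
f(h)=h+\kappa h^2\ \text{ and }\ g(h)=h^2\ \text{ near }0,\qquad g(h)>0\ \text{ for }h\neq0,\qquad f'\geq|g'|.
$$
Let $R_0$ be such that $H_\lambda\geq1$ for $|p|\geq R_0$ and all $\lambda$. Let $G(p)\geq0$ be a smooth function, equal to $0$ for $|p|\leq R_0$ and to $|p|^2/2$ for large $p$. We define
$$
F_\lambda:=f-\lambda g,\qquad K_\lambda:=F_\lambda(H_\lambda)+(2-\lambda)G,
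$$
so that
\begin{equation}\label{eq-mono}
-\partial_\lambda K_\lambda=F_\lambda'(H_\lambda)\,U+g(H_\lambda)+G
\end{equation}
is a sum of non-negative terms.

\textit{The discrete action.}
We fix $\tau=T/N_0$, with $N_0$ a large integer. The second derivatives of $K_\lambda$ are bounded. Hence, for all $(q,P)$, there is a unique orbit segment of $K_\lambda$ of duration $\tau$ with initial position $q$ and final momentum $P$. Denote by $p$ its initial momentum and by $Q$ its final position, positions being lifted to $\Rm^n$. We set
$$
S_\lambda(q,P):=P\cdot(Q-q)-\int_0^\tau(p\cdot\dot q-K_\lambda)\,dt.
$$
This function is $\Zm^n$-periodic in $q$, and it equals $\tau K_\lambda(P)$ for large $P$. The first variation formula gives
$$
\partial_PS_\lambda=Q-q,\qquad\partial_qS_\lambda=p-P,\qquad\partial_\lambda S_\lambda=\int_0^\tau\partial_\lambda K_\lambda\,dt\leq0.
$$

Given an integer $k$, let $N=kN_0$. Let $X$ be the space of sequences $(q_j,p_j)_{0\leq j<N}$ in $\Rm^{2n}$, modulo simultaneous integer translations of the $q_j$. With the convention $q_N:=q_0+k\alpha$, we define on $X$
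$$
\mA_\lambda:=\sum_{j=0}^{N-1}\big(p_j\cdot(q_{j+1}-q_j)-S_\lambda(q_j,p_j)\big),\qquad\mB_\lambda:=\mA_\lambda+\beta\cdot p_{N-1}.
$$
Thus $\mB_\lambda$ is given by the same formula as $\mA_\lambda$, but with $q_N=q_0+k\alpha+\beta$. The critical points of $\mA_\lambda$ and $\mB_\lambda$ are the closed orbits of $K_\lambda$ of period $kT$, in the classes $k\alpha$ and $k\alpha+\beta$ respectively. The critical value is the action $\int(p\cdot\dot q-K_\lambda)\,dt$. The kernel of the Hessian is the space of $kT$-periodic solutions of the linearized equation.

Both functions are non-decreasing in $\lambda$. At a critical point, their derivative in $\lambda$ is the integral of (\ref{eq-mono}) along the orbit. We call it the \emph{speed} of the critical point.

The norms of their gradients are proper functions on $X\times[0,1]$. Indeed, a bound on the gradient bounds the differences $p_j-p_{j-1}$ and the vectors $q_{j+1}-q_j-\tau(2-\lambda)p_j$. Summing the latter, we bound the $p_j$, and then the differences $q_{j+1}-q_j$.

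The difference $S_\lambda-S_{\lambda+1/5}$ is non-negative, and it is at least $\tau|P|^2/10$ for large $P$. There is therefore a constant $C>0$, \emph{independent of $k$}, such that $|\beta\cdot P|\leq C+S_\lambda-S_{\lambda+1/5}$ everywhere. It follows that $|\mB_\mu-\mA_\mu|\leq C+\mA_{\lambda+1/5}-\mA_\lambda$ for all $\mu$, whence
\begin{equation}\label{eq-compare}
\mB_\lambda\leq\mA_{\lambda+1/5}+C,\qquad\mA_\lambda\leq\mB_{\lambda+1/5}+C.
\end{equation}

We write $A_\lambda(b,b')$ for the pair $(\{\mA_\lambda<b'\},\{\mA_\lambda<b\})$, and we define $B_\lambda(b,b')$ in the same way with $\mB_\lambda$. These pairs grow when $\lambda$ decreases. All the maps below are induced by inclusions. Let $a:=k\int_\gamma p\,dq$.

\begin{lemma}\label{lem-descent}
Assume that, for each $\mu\in[\lambda,\lambda+1/5]$, all the critical points of $\mA_\mu$ with value in $[b,b']$ have speed greater than $5(b'-b)$. Then the map
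$$
H_*(A_{\lambda+1/5}(b,b'))\longrightarrow H_*(A_\lambda(b,b'))
$$
is zero. The same holds for $\mB$.
\end{lemma}

\begin{lemma}\label{lem-slow}
If $k$ is large, then for all $\lambda$ the function $\mB_\lambda$ has no critical point of speed at most $20C$, and $\mA_\lambda$ has no such critical point with value in $[a-3C,a+3C]\setminus\{a\}$.
\end{lemma}

\begin{lemma}\label{lem-class}
For each $k$ and each small enough $\sigma>0$, there is a class $\xi$ in $H_*(A_1(a-\sigma,a+\sigma))$ whose image in $H_*(A_0(a-\sigma,a+\sigma))$ is not zero.
\end{lemma}

Let us first see how these lemmas lead to a contradiction. We fix a large $k$, and then $\sigma<C$ and $\xi$. By Lemmas \ref{lem-descent} and \ref{lem-slow}, the three inclusions
\begin{align}
A_1(a-3C,a-\sigma)&\subset A_{4/5}(a-3C,a-\sigma),\label{eq-1}\\
B_{3/5}(a-2C,a+2C)&\subset B_{2/5}(a-2C,a+2C),\label{eq-2}\\
A_{1/5}(a+\sigma,a+3C)&\subset A_0(a+\sigma,a+3C)\label{eq-3}
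\end{align}
induce zero in homology. Denote by $\xi_\lambda$ the image of $\xi$ in $H_*(A_\lambda(a-\sigma,a+\sigma))$.

By (\ref{eq-1}) and the exact sequence of a triple, $\xi_{4/5}$ is the image of a class $\xi'$ of the pair $A_{4/5}(a-3C,a+\sigma)$. By (\ref{eq-compare}), we have the inclusions
$$
A_{4/5}(a-3C,a+\sigma)\subset B_{3/5}(a-2C,a+2C),
$$
$$
B_{2/5}(a-2C,a+2C)\subset A_{1/5}(a-\sigma,a+3C).
$$
In view of (\ref{eq-2}), the image of $\xi'$ in the homology of the last pair is zero. This image is also that of $\xi_{1/5}$. Consequently $\xi_{1/5}$ is the boundary of a class of the pair $A_{1/5}(a+\sigma,a+3C)$. This class is sent to zero by (\ref{eq-3}), so $\xi_0=0$. This contradicts Lemma \ref{lem-class}, and Theorem \ref{thm-cycle} follows.
\qed

\begin{proof}[Proof of Lemma \ref{lem-descent}]
Set $\varrho:=5(b'-b)$. Consider the closed set of pairs $(x,\mu)$, $\mu\in[\lambda,\lambda+1/5]$, such that $b\leq\mA_\mu(x)\leq b'$ and $\partial_\mu\mA_\mu(x)\leq\varrho$. It contains no critical point. Since $|\nabla\mA_\mu|$ is proper, it is bounded from below on this set by some $c>0$. Choose $D$ such that $Dc^2/(1+c)>\varrho$, and solve
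$$
x'(s)=-D\,\frac{\nabla\mA_\mu}{1+|\nabla\mA_\mu|},\qquad\mu=\lambda+1/5-s,\qquad s\in[0,1/5].
$$
The vector field is bounded, so the solutions exist on the whole interval. Along them, $\mA_\mu(x(s))$ is non-increasing, and its derivative is less than $-\varrho$ whenever its value is in $[b,b']$. The flow thus sends $\{\mA_{\lambda+1/5}<b'\}$ into $\{\mA_\lambda<b\}$ at time $1/5$. Moreover
$$
\mA_\lambda(x(s))\leq\mA_\mu(x(s))\leq\mA_{\lambda+1/5}(x(0)),
$$
so the flow is a homotopy of maps of pairs. The proof for $\mB$ is identical.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-slow}]
Consider a closed orbit of $K_\lambda$ of period $kT$ and of speed at most $20C$. The region $\{|p|\geq R_0\}$ is invariant, and $g(H_\lambda)$ is a positive constant on it. By (\ref{eq-mono}), the orbit avoids this region when $k$ is large. Hence $H_\lambda$ has a constant value $h$ along it, and $kTg(h)\leq20C$. So $h\to0$ as $k\to\infty$.

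After the time change of factor $F_\lambda'(h)\to1$, we get a closed orbit of $H_\lambda$ on which the integral of $U$ is at most $20C$. By Lemma \ref{lem-limit}, if $k$ is large, this orbit is the $j$-th iterate of $\theta_h$ for some $j\geq1$ and some $\theta$ in $\Theta$.

The vectors $k\alpha+\beta$ span pairwise distinct lines. For large $k$, none of them is a multiple of the class of an orbit of $\Theta$. This proves the statement on $\mB_\lambda$.

If the class is $k\alpha$, then $jm_\theta=k$, and the condition on the period reads
$$
T_\theta(h)/m_\theta=T\big(1+2(\kappa-\lambda)h\big).
$$
By (\ref{eq-kappa}), this equation has no small solution other than, possibly, $h=0$. The action is then $(k/m_\theta)\int_\theta p\,dq$. Its difference with $a$ is $k$ times one of finitely many constants. For large $k$, this difference is either zero or greater than $3C$ in absolute value.
\end{proof}

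\begin{proof}[Proof of Lemma \ref{lem-class}]
The time translates of the $k$-th iterate of $\gamma$ form a circle $Z\subset X$, which is critical with value $a$ for all the $\mA_\lambda$. The period of $\gamma_h$ for $K_\lambda$ is $T_\gamma(h)/F'_\lambda(h)$, and its derivative at $h=0$ is not zero by (\ref{eq-kappa}). Since $\gamma$ is hyperbolic, the only periodic solutions of the linearized equation are then the multiples of the vector field. So $Z$ is a non-degenerate critical manifold for each $\lambda$, and its index $i$ does not depend on $\lambda$.

By the Morse--Bott lemma, $\mA_0=a-|v^-|^2+|v^+|^2$ in a tubular neighborhood of $Z$. For small $\sigma$, the set $W:=\{v^-=0,\ |v^+|^2<\sigma\}$ is a closed submanifold of $\{\mA_0<a+\sigma\}$, of codimension $i$, on which $\mA_0\geq a$. The intersection number with $W$ is therefore a linear form on $H_i(A_0(a-\sigma,a+\sigma))$.

Let $\mathcal D$ be a small $i$-dimensional disc centered on $Z$, and tangent to a maximal negative subspace of the Hessian of $\mA_1$. We have $\mA_0\leq\mA_1<a$ on $\mathcal D$ away from the center, so $\mathcal D$ meets $W$ only at its center. This intersection is transverse, because the Hessian of $\mA_0$ is negative definite along $\mathcal D$ and non-negative along $W$. If $\sigma$ is small, then $\mA_1<a-\sigma$ on $\partial\mathcal D$, and we can take for $\xi$ the class of $\mathcal D$.
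\end{proof}

\section{Orbits above a closed curve}\label{sec-curve}

Let $H$ and $\alpha$ be as in Theorem \ref{thm-main}. In order to apply Theorem \ref{thm-cycle} with a potential $U$, we must control all the orbits which have the same projection as a given one.

\begin{proposition}\label{prop-curve}
In each non-empty open set $\mO\subset\mU_H$, there is a potential $u$ for which some closed curve $\Gamma\subset\Tm^n$ has the following properties.

The zero energy orbits of $H+u$ whose projection is contained in $\Gamma$ form a non-empty finite union $\Theta$ of hyperbolic periodic orbits. Their classes are non-zero multiples of $\alpha$. Each of them contains a twist point near whose projection $\Gamma$ is an embedded arc.
\end{proposition}

We use two known results.

The first one is Theorem 3 of \cite{AB}. Let $\Sigma\subset T^*M$ be contained in a countable union of submanifolds of positive codimension transverse to the fibers. Then, for a residual set of potentials $u$, every orbit of $H+u$ has points outside $\Sigma$ at times arbitrarily close to any time at which $\partial_pH\neq0$.

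The second one is the dense existence theorem of Biran, Polterovich and Salamon \cite{BPS}, see also \cite{W}. Let $K$ be a smooth coercive Hamiltonian on $\Tm^n\times\Rm^n$ which is negative on the zero section, and let $\alpha\in\Zm^n\setminus\{0\}$. Then the energies carrying a closed orbit of class $\alpha$ are dense in $\left]0,\infty\right[$. By a translation in the fibers, the zero section can be replaced by the graph of any closed one-form.

\begin{proof}[Proof of Proposition \ref{prop-curve}]
We proceed in four steps.

\textit{Analytic potentials.}
On each fiber, the analytic function $\Delta$ is not identically zero. Indeed, a regular level of $H(q,\cdot)$ is compact, and its farthest point from the origin is a twist point. At each point of $\Sigma:=\{\Delta=0\}$, some derivative of $\Delta$ in $p$ (possibly $\Delta$ itself) therefore vanishes and has a non-zero gradient in $p$. So the first quoted result applies to $\Sigma$. By compactness, the potentials having a zero energy orbit contained in $\Sigma$ form a closed subset of $\mU_H$. After shrinking $\mO$, we may thus assume that it contains no such potential.

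Let $u\in\mO$ be analytic; such potentials are dense. Along each zero energy orbit, $\Delta$ vanishes only on a discrete set of times. The projection of the orbit is an analytic immersion, which we parametrize by arc length as $Q:\Rm\to\Tm^n$.

Two embedded analytic arcs with a non-isolated common point coincide near this point. Suppose that two such curves satisfy $Q_1(s)=Q_2(s')$ for infinitely many pairs $(s,s')$ in a bounded set. By analytic continuation, there is then an identity
\begin{equation}\label{eq-same}
Q_2(s')\equiv Q_1(\pm s'+c),
\end{equation}
and $s=\pm s'+c$ for infinitely many of the pairs. An identity $Q(s)\equiv Q(c-s)$ is impossible, since it implies $Q'(c/2)=0$. A periodic orbit therefore runs some number $m\geq1$ of times along a closed curve which has finitely many multiple points. If its class is primitive, or if it has a neat time, then $m=1$ and all but finitely many times are neat.

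\textit{A hyperbolic orbit.}
By the dense existence theorem, after adding a small constant to $u$, there is a zero energy periodic orbit of class $\alpha$. As $\alpha$ is primitive, this orbit passes through a twist point at a neat time. Theorem \ref{thm-hyp} provides a potential in $\mO$ with a hyperbolic zero energy orbit which has a neat time, and whose class is a positive multiple of $\alpha$. These properties are stable under perturbation, so we may assume that the potential is analytic. We absorb it in $H$.

Call $\gamma$ this orbit and $Q$ the parametrization by arc length of its projection $\Gamma_0$. Let $l$ be the length of $\Gamma_0$, which $\gamma$ traverses once. Let $\Theta_0$ be the compact union of the zero energy orbits whose projection is contained in $\Gamma_0$. By (\ref{eq-same}), each of them runs along $Q$, in one direction or the other.

\textit{The set $\Theta_0$ has finitely many orbits.}
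Each orbit of $\Theta_0$ contains a twist point above a simple point of $\Gamma_0$. Near such a point, $\Theta_0$ is reduced to an arc of this orbit, by the uniqueness in Lemma \ref{lem-loc} (a). So $\Theta_0$ has countably many orbits, and each of them meets $\Sigma$ in a countable set. We can then choose a simple point $q_*$ of $\Gamma_0$ above which $\Theta_0$ has only twist points. These points are isolated in the compact set $\Theta_0\cap T^*_{q_*}\Tm^n$, so there are finitely many of them. We call them $x_0,\dots,x_\nu$, with $x_0\in\gamma$. Every orbit of $\Theta_0$ passes above $q_*$ infinitely often. Hence $\Theta_0$ is a finite union of periodic orbits, each of which covers $\Gamma_0$ with a non-zero degree.

\textit{Removing the non-hyperbolic orbits.}
We take coordinates $(t,y)$ on a small box around $q_*$, in which $\Gamma_0$ is the axis $y=0$. Let $\Phi_i$ be the operator of Section \ref{sec-loc} associated with $x_i$, and let $J_i$ be its linearization at $y=0$.

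We claim that \emph{the orbit $\theta$ of $x_i$ is hyperbolic if $J_i=J_0$}. The normal components of the Jacobi fields along $\theta$ are analytic normal fields along $Q:\Rm\to\Tm^n$. They form a space $\mJ_\theta$, which is isomorphic to the space of Jacobi fields by Lemma \ref{lem-loc} (b). If $J_i=J_0$, the spaces $\mJ_\theta$ and $\mJ_\gamma$ have the same germs at $q_*$, so they are equal by analytic continuation. On this space, the linearized return map of $\gamma$ acts as the translation of the parameter by $l$. That of $\theta$ acts as the translation by $ml$, where $m\neq0$ is the degree of $\theta$. So $L(\theta,H)$ is conjugate to $L(\gamma,H)^m$, which proves the claim.

A vector space is not a finite union of proper subspaces. There is thus a compactly supported curve $Y(t)$ such that $J_iY\neq J_0Y$ for every $i$ with $J_i\neq J_0$. For these $i$, and for small $\epsilon>0$, we have
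\begin{equation}\label{eq-kill}
\Phi_i[\epsilon Y]\neq\Phi_0[\epsilon Y].
\end{equation}
Let $\Gamma$ be the curve obtained from $\Gamma_0$ by replacing the axis by the graph of $\epsilon Y$, and let
$$
w(t,y):=\chi(y)\,\Phi_0[\epsilon Y](t)\cdot(y-\epsilon Y(t)).
$$
This potential is supported in the box, and it tends to $0$ with $\epsilon$. By Lemma \ref{lem-loc} (a), $\Gamma$ is the projection of a zero energy periodic orbit of $H+w$.

Now let $z$ be any zero energy orbit of $H+w$ above $\Gamma$. By compactness, if $\epsilon$ is small, $z$ is everywhere close to $\Theta_0$, so it crosses the box near one of the points $x_i$. During this crossing, $z$ is the lift of the graph of $\epsilon Y$ given by Lemma \ref{lem-loc} (a). Hence $\Phi_i[\epsilon Y]=\Phi_0[\epsilon Y]$, and $J_i=J_0$ by (\ref{eq-kill}). The orbit $\theta$ of $x_i$ is therefore hyperbolic.

At both ends of the crossing, $z$ coincides with $\theta$. It then follows $\theta$ until the next crossing, where the same argument applies. So $z$ is periodic, it is determined by $\theta$, and it tends to $\theta$ as $\epsilon\to0$. It is therefore hyperbolic, it has the same class as $\theta$, and it crosses the box along twist points.
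\end{proof}

\section{Transversality}\label{sec-trans}

We can now prove Theorem \ref{thm-main}. Hyperbolic orbits and their transverse homoclinic orbits persist under small perturbations, so only density has to be shown.

Let $\mO\subset\mU_H$ be open and non-empty, and let $u$, $\Gamma$ and $\Theta$ be given by Proposition \ref{prop-curve}. There is a closed neighborhood $V_0$ of $\Gamma$ such that the only zero energy orbits of $H+u$ above $V_0$ are those of $\Theta$. Otherwise, we would find other orbits above smaller and smaller neighborhoods of $\Gamma$. Each of them would have a point outside a fixed isolating neighborhood of $\Theta$, and in the limit we would get an orbit above $\Gamma$ which is not in $\Theta$.

Let $U\geq0$ be a potential whose zero set is $V_0$, and which is so small that $u-\lambda U\in\mO$ for all $\lambda\in[0,1]$. By Theorem \ref{thm-cycle}, there is $\lambda$ such that $\tilde H:=H+u-\lambda U$ has a cycle $z_1,\dots,z_r$ of $\Theta$. The next lemma adapts to our setting a perturbation which is classical for geodesic flows, see \cite{BW}.

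\begin{lemma}\label{lem-trans}
There is a potential $w$, vanishing near $\Gamma$, such that for all small $\epsilon\neq0$ the $z_i$ are orbits of $\tilde H+\epsilon w$ along which $W^u(\theta_i)$ and $W^s(\theta_{i+1})$ intersect transversally.
\end{lemma}

By the inclination lemma \cite{KH}, a transverse cycle gives a transverse homoclinic orbit to $\theta_1$. The class of $\theta_1$ is a non-zero multiple of $\alpha$, and $u-\lambda U+\epsilon w\in\mO$ for small $\epsilon$. This proves Theorem \ref{thm-main}.
\qed

\begin{proof}[Proof of Lemma \ref{lem-trans}]
In the past, $z_i$ passes arbitrarily close to the twist point of $\theta_i$ given by Proposition \ref{prop-curve}. During such a passage, its projection is not contained in $\Gamma$, since Lemma \ref{lem-loc} (a) would then imply that $z_i=\theta_i$. So $z_i$ contains a segment of twist points whose projection is an arc $c_i$ disjoint from $\Gamma$.

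Let $Z$ be the union of $\Gamma$ and of the projections of all the $z_j$. These projections are immersed curves, and they converge to $\Gamma$ at both ends. Near $c_i$, the set $Z$ is thus a finite union of compact embedded arcs. Each of these arcs either contains a subarc of $c_i$, and then coincides with $c_i$ near the interior points of this subarc, or misses a subarc of $c_i$. After shrinking $c_i$ finitely many times, we find a box which is disjoint from $\Gamma$, in which $Z$ coincides with $c_i$, and which has coordinates $(t,y)$ such that $c_i=\{y=0\}$.

Let $w_i$ be the product of $|y|^2$ with a non-negative bump function supported in this box and positive at its center, and let $w:=\sum_iw_i$. Then $w\geq0$ and $w$ vanishes on $Z$. So $dw=0$ and $d^2w\geq0$ on $Z$, and the $z_i$ are orbits of $\tilde H+\epsilon w$.

Fix $i$. Let $E^u_\epsilon(t)$ and $E^s_\epsilon(t)$ be the tangent spaces at $z_i(t)$ to $W^u(\theta_i)$ and $W^s(\theta_{i+1})$, for the Hamiltonian $\tilde H+\epsilon w$. They are Lagrangian and depend continuously on $\epsilon$. As $w$ vanishes near $\Gamma$, the first one is independent of $\epsilon$ for very negative $t$, and the second one for very positive $t$.

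Suppose that transversality fails for a sequence $\epsilon_j\to0$, $\epsilon_j\neq0$. There are then solutions $\zeta_j$ of the linearized equations, lying in $E^u_{\epsilon_j}\cap E^s_{\epsilon_j}$, such that $\zeta_j(0)$ is a unit vector orthogonal to the Hamiltonian vector field. Along a subsequence, they converge to a solution $\zeta$ for $\epsilon=0$, which lies in $E^u_0\cap E^s_0$ and defines a non-zero Jacobi field.

The symplectic product $\omega(\zeta_j,\zeta)$ vanishes for large $|t|$, because the two vectors then belong to the same Lagrangian subspace. Its derivative is $\pm\epsilon_j\,d^2w(\pi_*\zeta_j,\pi_*\zeta)$, which vanishes outside a fixed compact interval. Integrating, dividing by $\epsilon_j$ and passing to the limit, we obtain
$$
\int_{\Rm}d^2w(\pi_*\zeta,\pi_*\zeta)\,dt=0.
$$
The integrand is non-negative, so the normal component of $\zeta$ vanishes along a subarc of $c_i$. This contradicts Lemma \ref{lem-loc} (b).
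\end{proof}

\begin{thebibliography}{CDHR}

\bibitem[AB]{AB} S. Aslani, P. Bernard, \emph{Bumpy metric theorem in the sense of Ma\~n\'e for non-convex Hamiltonians}, arXiv:2201.06793.

\bibitem[B02]{B02} P. Bernard, \emph{Homoclinic orbits in families of hypersurfaces with hyperbolic periodic orbits}, J. Differential Equations 180 (2002).

\bibitem[B24]{B24} P. Bernard, \emph{Non-degeneracy of closed orbits for generic potentials}, arXiv:2312.07120.

\bibitem[BPS]{BPS} P. Biran, L. Polterovich, D. Salamon, \emph{Propagation in Hamiltonian dynamics and relative symplectic homology}, Duke Math. J. 119 (2003).

\bibitem[BR]{BR} S. Bolotin, P. Rabinowitz, \emph{Some geometrical conditions for the existence of chaotic geodesics on a torus}, Ergodic Theory Dynam. Systems 22 (2002).

\bibitem[BW]{BW} K. Burns, H. Weiss, \emph{Spheres with positive curvature and nearly dense orbits for the geodesic flow}, Ergodic Theory Dynam. Systems 22 (2002).

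\bibitem[CM]{CM} C. M. Carballo, J. A. G. Miranda, \emph{Jets of closed orbits of Ma\~n\'e generic Hamiltonian flows}, arXiv:1106.3500.

\bibitem[Ch]{Ch} M. Chaperon, \emph{Une id\'ee du type ``g\'eod\'esiques bris\'ees'' pour les syst\`emes hamiltoniens}, C. R. Acad. Sci. Paris 298 (1984).

\bibitem[CDHR]{CDHR} V. Colin, P. Dehornoy, U. Hryniewicz, A. Rechtman, \emph{Generic properties of 3-dimensional Reeb flows: Birkhoff sections and entropy}, Comment. Math. Helv. 99 (2024).

\bibitem[Co]{Co} G. Contreras, \emph{Geodesic flows with positive topological entropy, twist maps and hyperbolicity}, Ann. of Math. 172 (2010).

\bibitem[CMa]{CMa} G. Contreras, M. Mazzucchelli, \emph{Existence of Birkhoff sections for Kupka--Smale Reeb flows of closed contact 3-manifolds}, Geom. Funct. Anal. 32 (2022).

\bibitem[CMP]{CMP} G. Contreras, J. A. G. Miranda, L. G. Perona, \emph{Positive topological entropy of Tonelli Lagrangian flows}, arXiv:2402.11416.

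\bibitem[GG]{GG} V. Ginzburg, B. G\"urel, \emph{Hyperbolic fixed points and periodic orbits of Hamiltonian diffeomorphisms}, Duke Math. J. 163 (2014).

\bibitem[KH]{KH} A. Katok, B. Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.

\bibitem[KW]{KW} G. Knieper, H. Weiss, \emph{$C^\infty$ genericity of positive topological entropy for geodesic flows on $S^2$}, J. Differential Geom. 62 (2002).

\bibitem[M]{M} R. Ma\~n\'e, \emph{Generic properties and problems of minimizing measures of Lagrangian systems}, Nonlinearity 9 (1996).

\bibitem[O]{O} E. Oliveira, \emph{On generic properties of Lagrangians on surfaces: the Kupka--Smale theorem}, arXiv:math/0612444.

\bibitem[RR]{RR} L. Rifford, R. Ruggiero, \emph{Generic properties of closed orbits of Hamiltonian flows from Ma\~n\'e's viewpoint}, Int. Math. Res. Not. (2012).

\bibitem[Se]{Se} P. Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. 7 (1997).

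\bibitem[St]{St} M. Struwe, \emph{Existence of periodic solutions of Hamiltonian systems on almost every energy surface}, Bol. Soc. Brasil. Mat. 20 (1990).

\bibitem[T]{T} F. Takens, \emph{Homoclinic points in conservative systems}, Invent. Math. 18 (1972).

\bibitem[W]{W} J. Weber, \emph{Noncontractible periodic orbits in cotangent bundles and Floer homology}, Duke Math. J. 133 (2006).

\end{thebibliography}

\end{document}
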